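\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\A{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Non-minimizing solutions of finite energy]{Finite energy solutions of convex Euler--Lagrange equations need not be minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a finite energy solution of $\dv DF(Du)=0$, with $F$ convex and $u$ scalar, minimizes $\int F(Du)$. For integrands of power type we prove that it does, provided the sublevel sets of $F$ lose their central symmetry slowly enough. Under a complementary integral condition we construct infinitely many nowhere Lipschitz solutions with finite energy and zero boundary values. We also show that, for all $1<p<q$, equations with $(p,q)$-growth may have non-minimizing solutions of finite energy which lie in $W^{1,r}$ for every $r<q$. Hence the a priori assumption $u\in W^{1,q}_{\rm loc}$ in Marcellini's regularity theorem is optimal. Finally, weak exponentially harmonic functions of finite energy need not be unique or smooth.
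\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Euler--Lagrange equation, $(p,q)$-growth, exponential growth, convex integration.

\medskip\noindent
{\sc MSC (2020): 35D30, 35J60, 35A02, 49K20, 49N60}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be open and bounded. We consider the equation
\begin{equation}\label{EL}
\dv DF(Du)=0\qquad\text{in }\Omega,
\end{equation}
associated with the energy $\int_\Omega F(Du)\,dx$ of a scalar function $u$. Throughout the paper,
\begin{equation}\label{standing}
F\in C^1(\R^n)\text{ is convex},\qquad F(0)=0<F(\xi)\ \text{ for }\xi\ne0,\qquad \lim_{|\xi|\to\infty}\frac{F(\xi)}{|\xi|}=\infty,
\end{equation}
and $F^*$ is the convex conjugate of $F$. When $F$ is comparable to $|\xi|^p$, solving \eqref{EL} in $W^{1,p}$ is the same as minimizing the energy. The regularity theory beyond this case was developed by P. Marcellini \cite{M89,M91} for integrands with $(p,q)$-growth,
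\begin{equation}\label{pq}
L^{-1}(1+|\xi|)^{p-2}\,I\le D^2F(\xi)\le L(1+|\xi|)^{q-2}\,I .
\end{equation}
For $2\le p\le q$ he proved that minimizers are locally Lipschitz if $nq<(n+2)p$, and that solutions of \eqref{EL} are locally Lipschitz if $(n-2)q<np$, \emph{provided they belong to $W^{1,q}_{\rm loc}$}. See \cite{BM,BS} for later developments. For the exponential energy $\int e^{|Du|^2}$ of J. Eells and L. Lemaire \cite{EeL}, minimizers are smooth by \cite{DE,Li}.

The condition $u\in W^{1,q}_{\rm loc}$ allows one to test the equation with the solution, but it is stronger than finiteness of the energy. We say that $u\in W^{1,1}(\Omega)$ is a \emph{finite energy solution} if $F(Du)$ and $DF(Du)$ are integrable on $\Omega$ and \eqref{EL} holds in distributions. We say that it is a \emph{minimizer} if no $v\in u+W^{1,1}_0(\Omega)$ has smaller energy. The theory just recalled leaves open the following question:
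\begin{center}
\emph{is every finite energy solution a minimizer?}
\end{center}
The opposite implication is known under mild assumptions on the boundary values. M. Carozza, J. Kristensen and A. Passarelli di Napoli \cite{CKP14,CKP15}, and in greater generality L. Koch and J. Kristensen \cite{KK}, proved that minimizers solve \eqref{EL} and satisfy
\begin{equation}\label{dual}
DF(Du)\cdot Du=F(Du)+F^*(DF(Du))\in L^1(\Omega).
\end{equation}

We show that the answer depends on the shape of the sublevel sets $S_t\doteq\{F\le t\}$. Their degree of central symmetry is measured by
\[
a(t)\doteq\max\{\lambda\in[0,1]:\ -\lambda S_t\subset S_t\}.
\]
Section \ref{sec:pos} contains the following positive result, in which the ratio $q/p$ is unrestricted.

\begin{theorem}\label{t:pos}
Let $\Omega$ be convex. Assume that, for some $1<p\le q<\infty$,
\begin{equation}\label{power}
pF(\xi)\le DF(\xi)\cdot\xi\le qF(\xi)\qquad\text{whenever }F(\xi)\ge1,
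\end{equation}
and that
\begin{equation}\label{div}
\int_1^\infty a(t)\,\frac{dt}{t}=\infty .
\end{equation}
Then every finite energy solution of \eqref{EL} is a minimizer.
\end{theorem}

Two sources of non-uniqueness for scalar monotone equations are well known. The first is infinite energy, as in J. Serrin's linear example \cite{Se} and in \cite{AFS}. For the $p$-Laplacian, solutions slightly below the energy space are regular \cite{IS,Le}, while M. Colombo and R. Tione \cite{CT} constructed irregular ones further below; see also \cite{KMSX}, and \cite{SS} for very weak solutions under Orlicz growth. Closest to our work, C. J. P. Johansson \cite{J} obtained solutions of infinite energy for integrands of quadratic growth with different coefficients in two opposite directions. The second source is the Lavrentiev phenomenon for $x$-dependent integrands \cite{Z,BDS}. Neither occurs for a finite energy solution of \eqref{EL} with affine boundary values, since the affine function is a minimizer by Jensen's inequality.

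Nevertheless, the answer to the question is negative. Given a unit vector $\nu$, set
\begin{equation}\label{anu}
h(t)\doteq\max_{\xi\in S_t}\xi\cdot\nu,\qquad w(t)\doteq\max\{r:\,-r\nu\in S_t\},\qquad a_\nu(t)\doteq\frac{h(t)}{w(t)} .
\end{equation}
Since $a(t)w(t)\nu\in S_t$, we have $a\le a_\nu$.

\begin{theorem}\label{t:asym}
Assume that, for some unit vector $\nu$,
\begin{equation}\label{conv}
\int_1^\infty a_\nu(t)\,\frac{dt}{t}<\infty .
\end{equation}
Then \eqref{EL} has infinitely many finite energy solutions $u\in W^{1,1}_0(\Omega)$ which satisfy \eqref{dual} and are not Lipschitz in any ball. Their energy can be taken arbitrarily small.
\end{theorem}

None of these is a minimizer, as the only minimizer in $W^{1,1}_0(\Omega)$ is $0$. The theorem applies, with $\nu=e_1$, to the equations
\[
\Delta u+\partial_1\big((\partial_1u)_+^{q-1}\big)=0\quad(q>2),\qquad\qquad \Delta u+\partial_1\big(e^{\partial_1u}\big)=0 .
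\]
The second one comes from $F(\xi)=\frac12|\xi|^2+e^{\xi_1}-1-\xi_1$, which is analytic and uniformly convex. Thus the conclusion of Hilbert's nineteenth problem fails for finite energy solutions, already in the plane.

If $\Omega$ is convex, \eqref{power} holds and $a$ is comparable to $a_\nu$ for some $\nu$, the two theorems show that \eqref{div} is necessary and sufficient. Here is an explicit instance.

\begin{corollary}\label{c:log}
Let $\Omega$ be convex, $p>1$, $\beta>0$ and
\[
F(\xi)=|\xi|^p+\big[(\xi_1)_+\log^\beta\big(1+(\xi_1)_+\big)\big]^p .
\]
All finite energy solutions of \eqref{EL} are minimizers if and only if $\beta\le1$.
\end{corollary}

Let us compare this with \cite{KK}. The \emph{energy-extremals} defined there satisfy $\int DF(Du)\cdot D(v-u)\ge0$ for Lipschitz competitors $v$, which amounts to admitting $u$ as a test function. Our solutions violate this inequality. On the other hand, \cite[Theorem 1]{KK}, in its arXiv version, is phrased as a characterization of minimizers by \eqref{dual} and the equation tested with Lipschitz functions. By Theorem \ref{t:asym} these conditions are not sufficient. Their necessity, which is what is proved there, is unaffected.

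Next we show that no exponent below $q$ can replace $q$ in Marcellini's assumption, however small $q-p$ is.

\begin{theorem}\label{t:pq}
Let $1<p<q<\infty$. There are $F\in C^\infty(\R^n)$ satisfying \eqref{pq}, a linear function $\ell$, and infinitely many finite energy solutions $u\in C(\overline\Omega)\cap(\ell+W^{1,1}_0(\Omega))$ which satisfy \eqref{dual} and
\[
u\in W^{1,r}(\Omega)\ \text{ for every }r<q,\qquad u\notin W^{1,q}_{\rm loc}(\Omega).
\]
\end{theorem}

Our last result concerns radial integrands, for which $a\equiv1$. It shows that the upper bound in \eqref{power} cannot be dropped from Theorem \ref{t:pos}.

\begin{theorem}\label{t:exp}
Let $\gamma>\frac12$ and $F(\xi)=\exp\big((1+|\xi|^2)^{\gamma/2}\big)-e$. Then \eqref{EL} has infinitely many finite energy solutions $u\in C(\overline\Omega)\cap W^{1,1}_0(\Omega)$ which are not locally Lipschitz. For $\gamma=2$ they satisfy
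\[
\dv\big(e^{|Du|^2}Du\big)=0,\qquad\int_\Omega(1+|Du|)\,e^{|Du|^2}dx<\infty .
\]
\end{theorem}

We do not determine whether the value $\frac12$ is optimal, nor what happens when \eqref{div} fails and \eqref{conv} fails for every $\nu$. The three counterexamples rest on D. Faraco's staircase laminates \cite{F}. Section \ref{sec:plan} describes the mechanism and the earlier constructions on which it draws. The letter $C$ denotes constants which may change from line to line.

\section{When does the equation imply minimality?}\label{sec:pos}

We prove Theorem \ref{t:pos} by testing the equation with a Lipschitz truncation \cite{AF,Le,DMS}. At each level we use a norm adapted to $S_t$, so the constants must not depend on the norm.

\begin{lemma}\label{l:trunc}
Let $\Omega$ be convex, $N$ a norm on $\R^n$ and $\varphi\in W^{1,1}_0(\Omega)$. There is a Lipschitz function $\tilde\varphi$ on $\R^n$, vanishing outside $\Omega$, such that
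\[
N(D\tilde\varphi)\le C_n\ \text{ a.e.},\qquad |\{\tilde\varphi\ne\varphi\}|\le C_n\int_{\{N(D\varphi)>1\}}N(D\varphi)\,dx ,
\]
where $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
The statement is invariant under linear changes of variables. By John's ellipsoid theorem we may thus assume $|\xi|\le N(\xi)\le\sqrt n|\xi|$. Extend $\varphi$ by zero, and let $G$ be the set of its Lebesgue points in $\Omega$ at which the maximal function of $|D\varphi|$ is at most $2$. The weak type estimate gives
\[
|\Omega\setminus G|\le C_n\int_{\{|D\varphi|>1\}}|D\varphi|\,dx.
\]
Poincar\'e's inequality on dyadic balls shows that, for $x\in G$, the value $\varphi(x)$ differs from the average of $\varphi$ on $B_r(x)$ by at most $C_nr$, and that $\varphi$ is $C_n$-Lipschitz on $G$. If $r=2\dist(x,\Omega^c)$, a fixed portion of $B_r(x)$ lies outside the convex set $\Omega$. By Poincar\'e's inequality again, the average is then at most $C_nr$ in absolute value. Hence $\varphi$ is $C_n$-Lipschitz on $G\cup\Omega^c$, and we take its McShane extension.
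\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pos}]
Integrating \eqref{power} along rays we get $\lambda^pF(\xi)\le F(\lambda\xi)\le\lambda^qF(\xi)$ for $\lambda\ge1$ and $F(\xi)\ge1$. Therefore
\begin{equation}\label{incl}
(s/t)^{1/q}S_t\subset S_s\subset(s/t)^{1/p}S_t\qquad\text{for }1\le t\le s .
\end{equation}
Let $u$ be a finite energy solution, and let $v\in u+W^{1,1}_0(\Omega)$ have finite energy. For $t\ge1$ put
\[
\sigma\doteq DF(Du),\qquad\varphi\doteq v-u,\qquad H\doteq F(Du)+F(Dv),\qquad H_t\doteq\max\{H,t\}.
\]
Let $N_t$ be the norm with unit ball $S_t-S_t$. Since $Du,Dv\in S_{H_t}$, \eqref{incl} gives $N_t(D\varphi)\le(H_t/t)^{1/p}$. Let $\varphi_t$ be the function provided by Lemma \ref{l:trunc} for this norm, and let $E_t\doteq\{\varphi_t\ne\varphi\}$. As $S_t-S_t\subset\frac2{a(t)}S_t$, we obtain
\begin{equation}\label{Et}
D\varphi_t\in\frac{C}{a(t)}S_t\ \text{ a.e.},\qquad t\,|E_t|\le C\int_{\{H>t\}}H\Big(\frac tH\Big)^{1-1/p}dx .
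\end{equation}
In particular $|E_t|\to0$ as $t\to\infty$.

Next let $\eta\in S_t$ and $\lambda=(H_t/t)^{1/q}$. By convexity and \eqref{incl},
\[
\lambda\,\sigma\cdot\eta\le F(\lambda\eta)+\sigma\cdot Du\le F(\lambda\eta)+F(2Du)\le(1+2^q)H_t .
\]
Together with \eqref{Et}, this shows that $I_t\doteq\int_{E_t}\sigma\cdot D\varphi_t\,dx$ satisfies
\[
a(t)\,(I_t)_+\le C\int_{E_t}H_t\Big(\frac t{H_t}\Big)^{1/q}dx\le C\int_{\{H>t\}}H\Big[\Big(\frac tH\Big)^{1-1/p}+\Big(\frac tH\Big)^{1/q}\Big]dx .
\]
Summing two geometric series we find
\[
\sum_{k\ge0}a(2^k)\,(I_{2^k})_+\le C\int_\Omega H\,dx<\infty .
\]
For $2^k\le t\le2^{k+1}$ we have $S_{2^k}\subset S_t\subset2S_{2^k}$, and so $a(t)\le2a(2^k)$. Thus \eqref{div} gives $\sum_ka(2^k)=\infty$, and consequently $\liminf_k(I_{2^k})_+=0$.

Since $\sigma\in L^1(\Omega)$, the Lipschitz function $\varphi_t$ is admissible in \eqref{EL}. Moreover $D\varphi_t=Dv-Du$ a.e. outside $E_t$. By convexity,
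\[
\int_{\Omega\setminus E_t}\big(F(Dv)-F(Du)\big)dx\ge\int_{\Omega\setminus E_t}\sigma\cdot D\varphi_t\,dx=-I_t .
\]
Letting $t\to\infty$ along a suitable sequence, we conclude that $\int_\Omega F(Dv)\ge\int_\Omega F(Du)$.
\end{proof}

\section{The counterexamples: plan of the proofs}\label{sec:plan}

We call \emph{state} a pair $X=(\xi,\sigma)\in\R^n\times\R^n$. Solving \eqref{EL} means finding a gradient and a divergence-free field which, as a pair, take values in
\[
K_F\doteq\{(\xi,DF(\xi)):\ \xi\in\R^n\}.
\]
Such a pair can oscillate between two states whose difference lies in
\[
\Lambda\doteq\{(\xi,\sigma):\ \xi\cdot\sigma=0\}.
\]
In particular, either component can oscillate while the other stays fixed.

Start from a state $(-W\nu,Z\nu)$ with $W,Z>0$. We increase $W$ by splitting off the point of $K_F$ with second component $Z\nu$. Then we increase $Z$ by splitting off the point of $K_F$ with first component $-W\nu$, and we repeat. This alternating pattern is the one used in \cite{CT,J}. The product $\xi\cdot\sigma$ is affine in the directions of $\Lambda$, so its mean is preserved at each step. If the state which has not yet reached $K_F$ has weight $m$, the integral of $\xi\cdot\sigma=F(\xi)+F^*(\sigma)$ over the points left on $K_F$ equals the increase of $mWZ$. In the examples of infinite energy this quantity diverges.

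When $F$ grows much more slowly along $-\nu$ than along $\nu$, the points split off are close to $(0,Z\nu)$ and $(-W\nu,0)$, relative to $W$ and $Z$ respectively. Then $mWZ$ can converge to a finite positive limit. The resulting solution satisfies \eqref{dual}, but it cannot be used as a test function: the integration by parts fails by exactly this limit. For exponential growth the mechanism is different. There $mWZ$ diverges, but slowly enough for $F$ and $|DF|$, which are much smaller than $DF(\xi)\cdot\xi$, to remain integrable.

Section \ref{sec:stair} turns staircases into functions. It is a self-contained version, in our setting, of the scheme of Kleiner, M\"uller, Sz\'ekelyhidi and Xie \cite{KMSX}, in which a new staircase is started wherever an error is made; see also \cite{BKMSV}. This requires staircases from all states of an open set, which we construct in Sections \ref{sec:pq} and \ref{sec:exp}.

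Assumption \eqref{conv} concerns a single direction, so in Section \ref{sec:asym} we argue differently. One staircase gives a divergence-free field $\tau$ for which $v\mapsto\int\tau\cdot Dv$ does not vanish on functions of finite energy. Subtracting this term from the energy changes the minimizer but not the equation. Such linear perturbations are a known device in the study of the Lavrentiev phenomenon for non-autonomous integrands \cite{Z,BDS}.

\section{Staircase laminates}\label{sec:stair}

For a bounded open set $\omega\subset\R^n$, let $\A(\omega)$ be the space of pairs $(D\psi,\tau)$ such that $\psi\in W^{1,1}_0(\omega)$, $\tau\in L^1(\omega,\R^n)$, and the extension of $\tau$ by zero is divergence-free in $\R^n$. This is a closed subspace of $L^1$. Its elements have zero mean, and $\A(\omega')\subset\A(\omega)$ if $\omega'\subset\omega$. A map on $\omega$ is \emph{piecewise constant} if it is constant on each of countably many disjoint open sets which cover almost all of $\omega$.

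In this section $K$ and $U$ are disjoint sets of states, $U$ is open, and $c$ is a real-valued function on states with $c(X)\ge1+|X|$.

\begin{lemma}\label{l:split}
Let $X=\lambda X'+(1-\lambda)X''\in U$, with $\lambda\in(0,1)$ and $X'-X''\in\Lambda$. Let $d:U\to[0,\infty)$ be any function and let $\eps>0$. There are a piecewise constant $V=X+(D\psi,\tau)\in X+\A(\omega)$ and disjoint open sets $\omega',\omega''\subset\omega$ such that
\begin{enumerate}
\item $V=X'$ on $\omega'$, $V=X''$ on $\omega''$, $|\omega'|\le\lambda|\omega|$ and $|\omega''|\le(1-\lambda)|\omega|$;
\item on $E\doteq\omega\setminus(\omega'\cup\omega'')$ we have $V\in U$ a.e., and $\int_Ed(V)\,dx\le\eps|\omega|$.
\end{enumerate}
Moreover $\psi$, extended by zero, is Lipschitz, and $\sup|\psi|$ can be made arbitrarily small.
\end{lemma}

\begin{proof}
After a rotation, $X'-X''=(\alpha e_1,b)$ with $\alpha\in\R$ and $b\cdot e_1=0$. The matrix $J=b\otimes e_1-e_1\otimes b$ is skew-symmetric and $Je_1=b$. On $Q=(0,\rho)\times(-1,1)^{n-1}$ define
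\[
\zeta(x)\doteq\min\big\{(1-\lambda)x_1,\ \lambda(\rho-x_1),\ \delta(1-|x_2|),\dots,\delta(1-|x_n|)\big\}.
\]
Since $\zeta=0$ on $\partial Q$ and $J$ is skew, $(\alpha D\zeta,JD\zeta)\in\A(Q)$. Put $V=X+(\alpha D\zeta,JD\zeta)$.

Where the first term is the smallest, we have $V=X'$ and $x_1<\lambda\rho$. Where the second is the smallest, $V=X''$ and $x_1>\lambda\rho$. The rest of $Q$ has measure at most $(n-1)\rho\,\delta^{-1}|Q|$, and there $V$ takes only the values $X\pm\delta(\alpha e_i,Je_i)$, $i\ge2$. We first choose $\delta$ so that these finitely many values lie in $U$. They do not depend on $\rho$, so (2) holds on $Q$ for small $\rho$. Finally we cover almost all of $\omega$ with small disjoint homothetic copies of $Q$, and rescale $\zeta$ on each of them.
\end{proof}

\begin{definition}\label{d:stair}
A \emph{staircase from} $X\in U$ consists of states $X_j\in U$, $Y_j\in K$ and weights $1=m_0\ge m_1\ge\dots>0$, such that $X_0=X$,
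\[
m_jX_j=m_{j+1}X_{j+1}+(m_j-m_{j+1})Y_j,\qquad X_{j+1}-Y_j\in\Lambda\qquad\text{for all }j\ge0,
\]
and $m_j(1+|X_j|)\to0$. Its \emph{cost} is $\Gamma\doteq\sum_j(m_j-m_{j+1})\,c(Y_j)$.
\end{definition}

Summing the identities above gives $X=\sum_j(m_j-m_{j+1})Y_j$. Hence $\Gamma\ge1+|X|$.

\begin{lemma}\label{l:one}
Suppose there is a staircase from $X$ of cost $\Gamma<\infty$. Let $d:U\to[0,\infty)$ satisfy $d\ge|\cdot|$, and let $\eps>0$. There is a piecewise constant $V\in X+\A(\omega)$ with values in $K\cup U$ such that
\[
\int_{\{V\in K\}}c(V)\,dx\le\Gamma|\omega|,\qquad\int_{\{V\in U\}}d(V)\,dx\le\eps|\omega| .
\]
\end{lemma}

\begin{proof}
Let $V_0\equiv X$ and $\omega_0=\omega$. Suppose that $V_j\in X+\A(\omega)$ equals $X_j$ on an open set $\omega_j$ with $|\omega_j|\le m_j|\omega|$. If $m_{j+1}=m_j$, then $X_{j+1}=X_j$ and we change nothing. Otherwise we modify $V_j$ on $\omega_j$ by Lemma \ref{l:split}, with $X'=X_{j+1}$, $X''=Y_j$, $\lambda=m_{j+1}/m_j$ and error $2^{-j-1}\eps$. The new map $V_{j+1}$ equals $X_{j+1}$ on an open set $\omega_{j+1}\subset\omega_j$ of measure at most $m_{j+1}|\omega|$. The value $Y_j$ is assigned on a set of measure at most $(m_j-m_{j+1})|\omega|$.

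As $|\omega_j|\to0$, setting $V=V_j$ on $\omega\setminus\omega_j$ defines $V$ almost everywhere. The two estimates follow by summation, and they imply $V\in L^1$. Finally
\[
\|V-V_j\|_{L^1}\le\int_{\omega_j}|V|\,dx+m_j|X_j||\omega|\to0,
\]
so $V\in X+\A(\omega)$.
\end{proof}

\begin{prop}\label{p:exact}
Suppose there is a staircase of finite cost from every state of $U$. Then for every $X\in U$ there is $V=X+(D\psi,\tau)\in X+\A(\omega)$ such that $V\in K$ a.e. and $\int_\omega c(V)\,dx<\infty$. The extension of $\psi$ by zero is continuous.
\end{prop}

\begin{proof}
For each $Y\in U$ fix a staircase from $Y$ of finite cost $\Gamma(Y)$. We construct piecewise constant maps $V_i\in X+\A(\omega)$ with values in $K\cup U$, starting from $V_0\equiv X$. Write
\[
E_i\doteq\{V_i\in U\},\qquad \kappa_i\doteq\int_{E_i}\Gamma(V_i)\,dx .
\]
To obtain $V_{i+1}$, apply Lemma \ref{l:one} on each piece of $E_i$ on which $V_i$ is constant, with $d=\Gamma$ and $\eps=2^{-i-1}$. Since $c$ and $\Gamma$ are both at least $1+|\cdot|$,
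\[
\kappa_{i+1}\le2^{-i-1}|\omega|,\qquad\int_{E_i\setminus E_{i+1}}c(V_{i+1})\,dx\le\kappa_i,\qquad\|V_{i+1}-V_i\|_{L^1}\le2\kappa_i+\kappa_{i+1}.
\]
The modifications on the different pieces are thus summable in $L^1$, so $V_{i+1}\in X+\A(\omega)$. Moreover $V_i$ converges in $L^1$ to some $V\in X+\A(\omega)$. We have $V=V_i$ outside $E_i$, and $|E_i|\le\kappa_i\to0$. Hence $V\in K$ a.e. and $\int_\omega c(V)\le\sum_i\kappa_i<\infty$.

In the $j$-th use of Lemma \ref{l:split} on the $l$-th piece of $E_i$, we may require the supremum of the perturbation to be at most $2^{-i-j-l}$. Then $\psi$ is a uniformly convergent sum of continuous functions.
\end{proof}

\begin{corollary}\label{c:exact}
Let $F$ be strictly convex, and let the assumption of Proposition \ref{p:exact} hold with $K=K_F$. Let $(\xi_0,\sigma_0)\in U$ and $\ell(x)=\xi_0\cdot x$. Then \eqref{EL} has a distributional solution $u\in C(\overline\Omega)\cap(\ell+W^{1,1}_0(\Omega))$ with
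\begin{equation}\label{flux}
\int_\Omega c(Du,DF(Du))\,dx<\infty,\qquad\int_\Omega DF(Du)\,dx=|\Omega|\,\sigma_0,
\end{equation}
which is not locally Lipschitz. If \eqref{pq} holds, then $u\notin W^{1,q}_{\rm loc}(\Omega)$.
\end{corollary}

\begin{proof}
Fix a ball $B\Subset\Omega$, apply Proposition \ref{p:exact} separately on $B$ and on $\Omega\setminus\overline B$, and set $u=\ell+\psi$. This gives a solution satisfying \eqref{flux}. In addition $u-\ell\in W^{1,1}_0(B)$, and $DF(Du)$ has mean $\sigma_0$ on $B$.

Suppose that $u$ is Lipschitz on $B$, or that \eqref{pq} holds and $u\in W^{1,q}(B)$. In both cases $u-\ell$ is an admissible test function on $B$, so
\[
\int_B\big(DF(Du)-DF(\xi_0)\big)\cdot(Du-\xi_0)\,dx=0 .
\]
By strict convexity $Du=\xi_0$ on $B$. Hence $\sigma_0=DF(\xi_0)$, which contradicts $U\cap K_F=\emptyset$.
\end{proof}

\section{Asymmetric integrands}\label{sec:asym}

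By \eqref{standing}, the conjugate $F^*$ is finite, nonnegative and superlinear, and $F^*(0)=0$.

\subsection{Integration by parts and its failure}

One half of the integration by parts formula holds for every $F$. It follows from mollification and Fatou's lemma; compare \cite[Section 2]{CT}.

\begin{lemma}\label{l:sign}
If $(D\psi,\tau)\in\A(\Omega)$ and $F(D\psi),F^*(\tau)\in L^1$, then $\tau\cdot D\psi\in L^1$ and $\int\tau\cdot D\psi\,dx\ge0$.
\end{lemma}

\begin{proof}
Extend $\psi$ and $\tau$ by zero, and let $\rho_\eps$ be a standard mollifier. By the inequalities of Jensen and Young,
\[
F^*(\tau)+F(D\psi)\star\rho_\eps-\tau\cdot D(\psi\star\rho_\eps)\ge0 .
\]
As $\dv\tau=0$, the integral of this function over $\R^n$ is $\int F^*(\tau)+\int F(D\psi)$. By Fatou's lemma, the same number bounds the integral of the nonnegative function $F^*(\tau)+F(D\psi)-\tau\cdot D\psi$.
\end{proof}

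Under \eqref{conv} the inequality can be strict.

\begin{lemma}\label{l:strict}
Assume \eqref{conv}. For every ball $B$ there is $(D\psi,\tau)\in\A(B)$ with $F(D\psi),F^*(\tau)\in L^1$ and $\int_B\tau\cdot D\psi\,dx>0$.
\end{lemma}

\begin{proof}
With the notation of \eqref{anu}, set
\[
W_k\doteq w(2^k),\qquad Z_k\doteq\frac{2^k}{h(2^k)},\qquad k\ge0 .
\]
Convexity gives $S_t\subset S_{2t}\subset2S_t$. Hence both sequences are nondecreasing, and $a_\nu(2^k)\le2a_\nu(t)$ for $2^k\le t\le2^{k+1}$. By \eqref{conv},
\begin{equation}\label{sum}
\sum_k\frac{2^k}{W_kZ_k}=\sum_ka_\nu(2^k)<\infty .
\end{equation}
Also $W_k\to\infty$ because $F$ is finite, and $Z_k\to\infty$ because $F$ is superlinear. We claim that
\begin{equation}\label{levels}
F(-W_k\nu)=2^k,\qquad F^*(Z_k\nu)\le2^k .
\end{equation}
The equality follows from the definition of $w$. If $F(\xi)\le2^k$, then $Z_k\,\xi\cdot\nu\le2^k$. If $F(\xi)>2^k$, then $2^k\xi/F(\xi)\in S_{2^k}$, and so $Z_k\,\xi\cdot\nu\le F(\xi)$. This proves the inequality.

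Let $K=\{\xi=0\}\cup\{\sigma=0\}$, let $U$ be its complement, and let $c(X)=1+|X|+F(\xi)+F^*(\sigma)$. We use the following variant of the staircases of \cite{CFMM,LM}:
\[
\begin{aligned}
X_{2k}&=(-W_k\nu,Z_k\nu),&\quad Y_{2k}&=(0,Z_k\nu),&\quad m_{2k}&=\frac{W_0Z_0}{W_kZ_k},\\
X_{2k+1}&=(-W_{k+1}\nu,Z_k\nu),& Y_{2k+1}&=(-W_{k+1}\nu,0),& m_{2k+1}&=\frac{W_0Z_0}{W_{k+1}Z_k}.
\end{aligned}
\]
The identities of Definition \ref{d:stair} are immediate, and $m_j(1+|X_j|)\to0$ since $W_k,Z_k\to\infty$. By \eqref{levels} and superlinearity, $c(Y_{2k})+c(Y_{2k+1})\le C2^k$. Thus the cost is finite by \eqref{sum}.

Apply Lemma \ref{l:one} on $B$, with $d=c+|\xi\cdot\sigma|$ and $\eps=W_0Z_0/2$. Since $\xi\cdot\sigma=0$ on $K$, we obtain fields $(\xi,\sigma)=X_0+(2D\psi,2\tau)$, with $(D\psi,\tau)\in\A(B)$, such that
\[
F(\xi),\ F^*(\sigma)\in L^1(B),\qquad\int_B|\xi\cdot\sigma|\,dx\le\tfrac12W_0Z_0|B| .
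\]
By convexity, $2F(D\psi)\le F(\xi)+F(W_0\nu)$ and $2F^*(\tau)\le F^*(\sigma)+F^*(-Z_0\nu)$. Finally $D\psi$ and $\tau$ have zero mean, so
\[
4\int_B\tau\cdot D\psi\,dx=\int_B\xi\cdot\sigma\,dx+W_0Z_0|B|>0. \qedhere
\]
\end{proof}

\subsection{A perturbed minimum problem}

\begin{proof}[Proof of Theorem \ref{t:asym}]
Let $B_1,B_2,\dots$ be the balls contained in $\Omega$ with rational centre and radius, and let $(D\psi_j,\tau_j)\in\A(B_j)$ be given by Lemma \ref{l:strict}. Choose $\alpha_j>0$ such that
\[
\sum_j\alpha_j\le\frac12,\qquad\sum_j\alpha_j\int\big(|\tau_j|+F^*(\tau_j)\big)dx<\infty,
\]
and set $\tau\doteq\sum_j\alpha_j\tau_j$. This field is integrable and divergence-free. By convexity, $F^*(2\tau)$ and $F^*(\tau-\alpha_j\tau_j)$ are integrable. Lemma \ref{l:sign}, applied to $\psi_j$ and $\tau-\alpha_j\tau_j$, shows that $\tau\cdot D\psi_j\in L^1$ and
\begin{equation}\label{positive}
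\int\tau\cdot D\psi_j\,dx\ge\alpha_j\int\tau_j\cdot D\psi_j\,dx>0\qquad\text{for every }j .
\end{equation}

\medskip\noindent\emph{Step 1: minimization.} Fix $\theta\in(0,1]$ and define
\[
G(x,\xi)\doteq F(\xi)-\theta\tau(x)\cdot\xi,\qquad\mathcal G(v)\doteq\int_\Omega G(x,Dv)\,dx,\qquad v\in W^{1,1}_0(\Omega).
\]
Young's inequality gives
\begin{equation}\label{coerc}
G(x,\xi)\ge\tfrac12F(\xi)-\tfrac\theta2F^*(2\tau(x)).
\end{equation}
Hence $\mathcal G$ takes values in $(-\infty,\infty]$. It is convex and, by Fatou's lemma, lower semicontinuous. By \eqref{coerc} and the superlinearity of $F$, the gradients of a minimizing sequence are equi-integrable. Thus $\mathcal G$ has a minimizer $u=u_\theta$. From $\mathcal G(u)\le\mathcal G(0)=0$ we get
\begin{equation}\label{small}
\int_\Omega F(Du)\,dx\le\theta\int_\Omega F^*(2\tau)\,dx .
\end{equation}
Since $F(Du)$ and $G(\cdot,Du)$ are integrable, so is $\tau\cdot Du$.

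\medskip\noindent\emph{Step 2: the equation.} Put $\sigma\doteq DF(Du)$, and let $\mathcal G(v)<\infty$. For $0<s\le1$ the functions
\[
\frac{G(x,Du+s(Dv-Du))-G(x,Du)}{s}
\]
are integrable and have nonnegative integral. They decrease as $s\downarrow0$. By monotone convergence, their limit is integrable and
\begin{equation}\label{VI}
\int_\Omega(\sigma-\theta\tau)\cdot(Dv-Du)\,dx\ge0 .
\end{equation}
The choice $v=0$ shows that $\sigma\cdot Du\in L^1$. This is \eqref{dual}, and it implies $\sigma\in L^1$ because $F^*$ is superlinear. Now take $v=\lambda\varphi$, with $\varphi\in C^\infty_c(\Omega)$. Since \eqref{VI} holds for all $\lambda\in\R$,
\[
\int_\Omega\sigma\cdot D\varphi\,dx=\theta\int_\Omega\tau\cdot D\varphi\,dx=0 .
\]
So $u$ is a finite energy solution of \eqref{EL}.

\medskip\noindent\emph{Step 3: irregularity.} Suppose that $Du$ is bounded on some $B_j$, and let $v=u+\psi_j/2$. On $B_j$ we have $2F(Dv)\le F(2Du)+F(D\psi_j)$, hence $\mathcal G(v)<\infty$. The field $\sigma$ is bounded and divergence-free on $B_j$, and $\psi_j\in W^{1,1}_0(B_j)$. Therefore $\int\sigma\cdot D\psi_j=0$, and \eqref{VI} gives $\int\tau\cdot D\psi_j\le0$. This contradicts \eqref{positive}.

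Thus $u_\theta$ is not Lipschitz in any ball, and in particular its energy is positive. By \eqref{small} the energy tends to zero with $\theta$, so infinitely many of the $u_\theta$ are distinct.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:log}]
The function $g(r)=r\log^\beta(1+r)$ is convex and increasing on $[0,\infty)$, and $g\le rg'\le(1+\beta)g$. Hence \eqref{standing} and \eqref{power} hold, with $q=p(1+\beta)$. For $t\ge2$, the set $S_t$ lies between the balls centred at $0$ of radii $C^{-1}t^{1/p}(\log t)^{-\beta}$ and $t^{1/p}$. For $\nu=e_1$ we have $w(t)=t^{1/p}$ and $h(t)\le Ct^{1/p}(\log t)^{-\beta}$. Therefore
\[
C^{-1}(\log t)^{-\beta}\le a(t)\le a_{e_1}(t)\le C(\log t)^{-\beta}.
\]
Theorem \ref{t:pos} applies if $\beta\le1$, and Theorem \ref{t:asym} applies if $\beta>1$.
\end{proof}

\section{Integrands with $(p,q)$-growth}\label{sec:pq}

In this section we prove Theorem \ref{t:pq}. The previous argument gives no integrability beyond the energy class, so we use Corollary \ref{c:exact} instead.

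\subsection{Choice of the integrand}

Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $g$ vanish on $(-\infty,\frac12]$ and satisfy $g''(r)=\chi(r)r^{q-2}$ for $r>0$. Then $g$ is smooth, convex and nonnegative, and
\[
g''(r)\le C(1+|r|)^{q-2},\qquad g(r)\ge C^{-1}r_+^q-C .
\]
Fix a unit vector $\nu$ and define
\[
F(\xi)\doteq(1+|\xi|^2)^{p/2}-1+\int_{B_{1/2}(\nu)}g(\xi\cdot z)\,dz .
\]
The first term gives the lower bound in \eqref{pq}. The upper bound follows from
\[
\int_{B_2(0)}(1+|\xi\cdot z|)^{q-2}dz\le C(1+|\xi|)^{q-2},
\]
which holds because $q-2>-1$. In particular $F$ is strictly convex and satisfies \eqref{standing}, so $DF$ is a bijection of $\R^n$.

\begin{lemma}\label{l:cones}
If $W,Z\ge1$, $|x+\nu|<\frac18$ and $|y-\nu|<\frac18$, then
\[
|DF(Wx)|\le CW^{p-1},\qquad|(DF)^{-1}(Zy)|\le CZ^{1/(q-1)} .
\]
\end{lemma}

\begin{proof}
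We have $x\cdot z<0$ for all $z\in B_{1/2}(\nu)$. Hence the integral term does not contribute to $DF(Wx)$, and the first bound follows.

If $|y'-\nu|<\frac14$, Jensen's inequality on $B_{1/4}(y')\subset B_{1/2}(\nu)$ gives $F(\xi)\ge|B_{1/4}|\,g(\xi\cdot y')$. Therefore $F^*(Zy')\le CZ^{q/(q-1)}$. Now let $\eta=(DF)^{-1}(Zy)$, which is not zero, and take $y'=y+\eta/(8|\eta|)$. Then
\[
CZ^{q/(q-1)}\ge F^*(Zy')\ge Zy'\cdot\eta-F(\eta)=F^*(Zy)+\tfrac18Z|\eta|\ge\tfrac18Z|\eta| . \qedhere
\]
\end{proof}

\subsection{An open family of staircases}

For $k\ge4$ consider the increasing sequences
\[
W_k\doteq2^k,\qquad Z_k\doteq\big(2^k/k^2\big)^{q-1}.
\]
By Lemma \ref{l:cones}, for $x$ and $y$ as in its statement,
\begin{equation}\label{epsk}
|(DF)^{-1}(Z_ky)|\le\eps_kW_k,\qquad|DF(W_{k+1}x)|\le\eps_kZ_k,
\end{equation}
where $\eps_k\doteq C\big(k^{-2}+2^{k(p-q)}k^{2(q-1)}\big)$. This sequence is summable because $p<q$. Set $r_k\doteq\frac18-\sum_{j\ge k}\eps_j$, and fix $k_0\ge4$ with $r_{k_0}>0$. Let $U$ be the union, over $k\ge k_0$, of the open sets
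\[
\begin{aligned}
U_k&\doteq\{(W_kx,Z_ky):\ |x+\nu|<r_k,\ |y-\nu|<r_k\},\\
U_k'&\doteq\{(W_{k+1}x,Z_ky):\ |x+\nu|<r_{k+1},\ |y-\nu|<r_k\}.
\end{aligned}
\]
We have $\xi\cdot\sigma<0$ on $U$, so $U\cap K_F=\emptyset$.

Consider a state of $U_k$, and let $\eta=(DF)^{-1}(Z_ky)$. Then
\[
(W_kx,Z_ky)=\tfrac12(W_{k+1}x',Z_ky)+\tfrac12(\eta,Z_ky),\qquad x'\doteq x-\frac{\eta}{2W_k}.
\]
By \eqref{epsk}, the first state on the right belongs to $U_k'$. Consider next a state of $U_k'$, and let $\lambda=Z_k/Z_{k+1}$. Then
\[
(W_{k+1}x,Z_ky)=\lambda(W_{k+1}x,Z_{k+1}y')+(1-\lambda)\big(W_{k+1}x,DF(W_{k+1}x)\big),
\]
where $y'\doteq y-(1-\lambda)DF(W_{k+1}x)/Z_k$. By \eqref{epsk}, the first state on the right belongs to $U_{k+1}$. In both splittings the second state lies in $K_F$, and the difference of the two states lies in $\Lambda$.

Starting from any $X\in U$, we alternate these splittings. The states reached in $U_k$ and $U_k'$ have weight at most $C_X/(W_kZ_k)$, with $C_X$ independent of $k$, and norm at most $C(W_k+Z_k)$. So we obtain a staircase from $X$. By \eqref{epsk}, the two points of $K_F$ produced at level $k$ satisfy
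\[
|\xi|\le3W_k,\qquad|\sigma|\le2Z_k,\qquad|\xi||\sigma|\le3\eps_kW_kZ_k .
\]
Choose
\[
c(\xi,\sigma)\doteq1+|(\xi,\sigma)|+|\xi||\sigma|+\frac{|\xi|^q}{\log^{2q}(2+|\xi|)} .
\]
The cost is then bounded by a multiple of
\[
\sum_{k\ge k_0}\Big(\frac1{Z_k}+\frac1{W_k}+\eps_k+\frac{W_k^{q-1}}{k^{2q}Z_k}\Big).
\]
The last term equals $k^{-2}$, so this sum is finite.

\begin{proof}[Proof of Theorem \ref{t:pq}]
Apply Corollary \ref{c:exact} with $\xi_0=-W_{k_0}\nu$ and $\sigma_0=Z_{k_0}y$, where $|y-\nu|<r_{k_0}$. By \eqref{flux}, different choices of $y$ give different solutions with the same boundary values. None of them is in $W^{1,q}_{\rm loc}(\Omega)$. The term $|\xi||\sigma|$ in $c$ gives \eqref{dual}, and hence finite energy. The last term gives $u\in W^{1,r}(\Omega)$ for every $r<q$.
\end{proof}

\section{Integrands with exponential growth}\label{sec:exp}

Here we prove Theorem \ref{t:exp}. Write $g(r)=(1+r^2)^{\gamma/2}$ and $\phi=(e^g)'$, so that $DF(r\nu)=\phi(r)\nu$ for $r\in\R$ and $|\nu|=1$. We have
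\[
\phi'(r)=\gamma(1+r^2)^{\gamma/2-2}\big[1+(\gamma-1)r^2+\gamma r^2g(r)\big]e^{g(r)},
\]
and the bracket is at least $1+(2\gamma-1)r^2$. Hence $\phi$ is an odd increasing bijection of $\R$, and $F$ is strictly convex. Let $K=K_F$, let $U$ be its complement, and let $c(X)=1+|X|+F(\xi)$. We construct a staircase of finite cost from every state of $U$.

\subsection{The main staircase}

For large $k$ define positive numbers $T_k$, $W_k$, $Z_k$ by
\[
g(T_k)=k,\qquad g(W_k)=k-2\log k,\qquad Z_k=\phi(T_k).
\]
Using $g^{-1}(s)=(s^{2/\gamma}-1)^{1/2}$ we find, as $k\to\infty$,
\begin{equation}\label{asy}
T_k\sim W_k\sim k^{1/\gamma},\qquad W_{k+1}-W_k\sim\frac{W_k}{\gamma k},\qquad Z_k\sim\gamma k^{1-1/\gamma}e^k,\qquad\phi(W_{k+1})\le\frac{CZ_k}{k^2}.
\end{equation}
Fix a unit vector $\nu$, and abbreviate the state $(r\nu,z\nu)$ by $[r,z]$. We split
\[
\begin{aligned}
{}[-W_k,Z_k]&=\lambda_k[-W_{k+1},Z_k]+(1-\lambda_k)[T_k,Z_k],\\
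[-W_{k+1},Z_k]&=\mu_k[-W_{k+1},Z_{k+1}]+(1-\mu_k)[-W_{k+1},-\phi(W_{k+1})],
\end{aligned}
\]
where
\[
\lambda_k=\frac{W_k+T_k}{W_{k+1}+T_k},\qquad\mu_k=\frac{Z_k+\phi(W_{k+1})}{Z_{k+1}+\phi(W_{k+1})} .
\]
In each line the last state lies in $K_F$, and the direction of splitting lies in $\Lambda$. By \eqref{asy},
\[
1-\lambda_k\sim\frac1{2\gamma k},\qquad\mu_k\le\Big(1+\frac C{k^2}\Big)\frac{Z_k}{Z_{k+1}} .
\]
Since $\gamma>\frac12$, we can fix $\kappa$ with
\[
\max\Big\{0,\frac1\gamma-1\Big\}<\kappa<\frac1{2\gamma}.
\]
Start from $[-W_l,Z_l]$, with $l$ large. The state $[-W_k,Z_k]$ then receives the weight
\[
M_k=\prod_{j=l}^{k-1}\lambda_j\mu_j\le\frac{C_l}{k^{\kappa}Z_k}.
\]
As $\kappa>0$, we have $M_k(1+W_{k+1}+Z_k)\to0$, so this is a staircase.

The point $[T_k,Z_k]$ has weight at most $CM_k/k$, and there $c\le C(Z_k+e^k)$. The point $[-W_{k+1},-\phi(W_{k+1})]$ has weight at most $M_k$, and there $c\le Ck^{-2}(Z_k+e^k)$. By \eqref{asy} and the choice of $\kappa$, the cost is at most
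\[
C_l\sum_{k\ge l}k^{-1-\kappa}\big(1+k^{1/\gamma-1}\big)<\infty .
\]

\subsection{Reduction of an arbitrary state and conclusion}

It remains to lead any $X=(\xi,\sigma)\in U$ to a state $[-W_l,Z_l]$ by finitely many splittings in directions of $\Lambda$, each with one endpoint in $K_F$ and the other in $U$.

\medskip\noindent\emph{Case 1: $\xi$ and $\sigma$ are linearly dependent.} Then $X=[r,z]$ for some unit vector $\nu$, with $z\ne\phi(r)$. Replacing $\nu$ by $-\nu$ if necessary, we may assume $z>\phi(r)$. Choose $l$ large, with $-W_l<r$ and $Z_l>z$. We first split $X$ between $[\phi^{-1}(z),z]\in K_F$ and $[-W_l,z]\in U$. Then we split the latter between $[-W_l,-\phi(W_l)]\in K_F$ and $[-W_l,Z_l]$.

\medskip\noindent\emph{Case 2: $\xi$ and $\sigma$ span a plane.} This plane is invariant under $DF$. We identify it isometrically with $\mathbb C$, so that $\operatorname{Re}(\bar\xi\sigma)=\xi\cdot\sigma$ and $\operatorname{Im}(\bar\xi\sigma)\ne0$. Since $\sigma\ne DF(\xi)$, the function
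\[
\eta\mapsto\overline{(\xi-\eta)}\,\big(\sigma-DF(\eta)\big)
\]
does not vanish on a small circle centred at $\xi$, and it has winding number $-1$ there. It therefore meets both halves of the imaginary axis. Choose $\eta$ on the circle at which its value is $iP$, with $P$ real and $P\operatorname{Im}(\bar\xi\sigma)<0$. Then $Y\doteq(\eta,DF(\eta))$ satisfies $X-Y\in\Lambda$.

Put $(\xi_s,\sigma_s)\doteq Y+s(X-Y)$. The quadratic polynomial $s\mapsto\operatorname{Im}(\bar\xi_s\sigma_s)$ has leading coefficient $P$, and it has the opposite sign at $s=1$. So it has a root $s>1$. For this root, $X'\doteq(\xi_s,\sigma_s)$ has linearly dependent components, and
\[
X=\frac1sX'+\Big(1-\frac1s\Big)Y .
\]
Moreover $X'-Y\in\Lambda$ and $\xi_s\ne\eta$, so the strict monotonicity of $DF$ excludes $X'\in K_F$. We are thus reduced to Case 1.

\begin{proof}[Proof of Theorem \ref{t:exp}]
We have verified the assumption of Proposition \ref{p:exact}. Apply Corollary \ref{c:exact} with $\xi_0=0$ and any $\sigma_0\ne0$. By \eqref{flux} and the choice of $c$, the resulting functions are finite energy solutions, and they are distinct for distinct $\sigma_0$. None of them is locally Lipschitz.
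\end{proof}

\begin{remark}
These solutions cannot satisfy \eqref{dual}. Otherwise, $F$ being even, Lemma \ref{l:sign} would apply to $\psi=-u$ and $\tau=\frac12(DF(Du)-\sigma_0)$. It would give $\int_\Omega DF(Du)\cdot Du\,dx\le0$, that is, $u=0$.
\end{remark}

\end{document}
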